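# Uniform exponential growth and a uniform Tits alternative for CAT(0) cube complexes of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a group $G$ with finite generating set $S$ act on a CAT(0) cube complex of dimension $d$. We prove that either $G$ preserves a Euclidean flat, possibly a point, or two words of length at most $12d^3$ in $S$ freely generate a free semigroup. There is no assumption on the action and no further assumption on the complex. This extends the theorems of Kar–Sageev and Gupta–Jankiewicz–Ng from square complexes to all dimensions. If $G$ fixes no point, some word of length at most $2d$ is hyperbolic. If point stabilizers have order at most $m$ and $G$ is not virtually abelian, two words of length bounded in terms of $d$ and $m$ freely generate a free group.

## 1. Introduction

For a group $G$ with finite generating set $S$, let $|g|$ be the word length with respect to $S\cup S^{-1}$, and put
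$$\omega(G,S)=\lim_{n\to\infty}\#\{g:|g|\le n\}^{1/n},\qquad \omega(G)=\inf_S\omega(G,S).$$
The group has *uniform exponential growth* if $\omega(G)>1$. If two elements of length at most $N$ freely generate a free semigroup, then $\omega(G,S)\ge 2^{1/N}$.

All actions on cube complexes are by cubical automorphisms. A *flat* is a copy of $\mathbb E^n$, $n\ge0$, isometrically embedded for the CAT(0) metric. Thus points and lines count as flats.

### Previous results

The case of trees goes back to Bucher and de la Harpe [BdlH]. Kar and Sageev [KS] proved that a finitely generated group acting freely on a CAT(0) square complex is virtually abelian or satisfies $\omega(G)\ge 2^{1/10}$. Gupta, Jankiewicz and Ng [GJN] proved the following.

* A finitely generated group acting on a CAT(0) square complex preserves a flat or satisfies $\omega(G)\ge 2^{1/600}$. This is their main theorem.
* In dimensions $2$ and $3$, a two-generated group without a global fixed point contains a hyperbolic element of bounded length. Their proof uses the finiteness of the Burnside groups $B(2,2)$ and $B(2,6)$, and they leave higher dimensions open.
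* In higher dimensions, a growth bound depending only on the dimension holds for free actions under extra hypotheses: the complex has isolated flats and admits a geometric action, or it is hyperbolic and the action is weakly properly discontinuous. This builds on Jankiewicz [J].

Other results in higher dimensions use additional structure, and their constants depend on it. Abbott, Ng and Spriano [ANS] treat many virtually torsion-free hierarchically hyperbolic groups. Wan and Yang [WY] treat certain proper actions on products of hyperbolic spaces. Zalloum [Z] finds uniformly short free subgroups in virtually compact special groups, and for free cocompact actions on irreducible complexes with a factor system.

The Tits alternative for cube complexes is due to Sageev–Wise [SW] and Caprace–Sageev [CS]. An effective version was asked for by Hagen, by Abbott–Ng–Spriano and by Sageev; see the introduction of [Z]. To our knowledge, even uniform exponential growth was open for general groups acting freely and cocompactly in dimension $3$.

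Finite dimension is essential. Sauer and Schesler [SS] recently showed that Thompson's group $V$, which acts properly on an infinite-dimensional CAT(0) cube complex, has non-uniform exponential growth.

### New results

Throughout, $X$ is a CAT(0) cube complex of dimension at most $d$, where $d\ge1$, and $G$ is a group with finite generating set $S$ acting on $X$. We do not assume that $X$ is locally finite.

**Theorem A.** *Exactly one of the following holds.*

1. *There are $a,b\in G$ with $|a|,|b|\le 12d^3$ and a halfspace $h$ such that $ah$ and $bh$ are disjoint subsets of $h$. In particular, $a$ and $b$ freely generate a free semigroup.*
2. *$G$ preserves a flat $F\subseteq X$, and the image of $G$ in $\operatorname{Isom}(F)$ is discrete and cocompact.*

*Consequently, $G$ preserves a flat or $\omega(G)\ge 2^{1/(12d^3)}$.*

This extends the main theorem of [GJN] to every dimension. For $d=2$ it replaces $600$ by $96$.

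**Corollary B.** *If point stabilizers are finite, then $G$ is virtually abelian or $\omega(G)\ge 2^{1/(12d^3)}$.*

The next theorem settles the question left open in [GJN]. It is a quantitative form of the fixed point theorem of Sageev [S] and Leder–Varghese [LV].

**Theorem C.** *If $G$ fixes no point of $X$, there are $g\in G$ with $|g|\le 2d$ and a halfspace $h$ with $gh\subsetneq h$. In particular, $g$ is hyperbolic.*

When stabilizers are bounded, we obtain free groups as well.

**Theorem D.** *There is an explicit $N(d,m)$ with the following property. If all point stabilizers have order at most $m$ and $G$ is not virtually abelian, then two elements of length at most $N(d,m)$ freely generate a free group of rank $2$.*

Theorem D applies to all free actions, and to all finitely generated subgroups of groups acting properly and cocompactly.

Section 7 shows that $2d$ is optimal for the first assertion of Theorem C, and that $N(d,m)$ must depend on both variables. It also shows that the best length bound in Theorem A is at least $d+1$. We do not claim that the exponent $3$ is optimal.

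**Borrowed ideas.** Ping-pong on halfspaces and skewer sets are used as in [KS] and [J]. Composing two flips to skewer a hyperplane comes from [CS]. The counting functions in Sections 5 and 6 are versions of the transfer characters in Caprace's appendix to [CFI].

## 2. Preliminaries

We regard a halfspace $h$ as a set of vertices and write $h^*$ for its complement. Both are nonempty. Halfspaces $h,k$ are

* *comparable* if $h\subseteq k$ or $k\subseteq h$;
* *disjoint* if $h\cap k=\emptyset$;
* *covering* if $h^*\cap k^*=\emptyset$;
* *transverse* if none of these holds.

Fix a vertex $x$, and let $\rho$ be the CAT(0) metric. We use the following standard facts.

**(F1)** For vertices $y,z$, the number $\delta(y,z)$ of halfspaces containing $z$ but not $y$ is finite and equals their combinatorial distance [S]. Moreover, $\rho\le\delta\le\sqrt d\,\rho$ on vertices.

**(F2)** There are no $d+1$ pairwise transverse halfspaces [S].

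**(F3)** $X$ is complete, so a group of automorphisms with a bounded orbit has a nonempty closed convex fixed set [BH, II.2.8]. Every automorphism of $X$ is semisimple [B], and so is its restriction to a nonempty invariant closed convex set [BH, II.6.2].

**(F4)** If a virtually $\mathbb Z^n$ group acts properly by semisimple isometries on a complete CAT(0) space, then it preserves an $n$-dimensional flat and acts cocompactly on it [BH, II.7.2].

We say that $g$ *compresses* $h$ if $gh\subsetneq h$, and we put
$$\operatorname{Sk}(g)=\{h: g^p\text{ compresses }h\text{ for some }p\ge1\}.$$
This set is $g$-invariant. Also, $h\in\operatorname{Sk}(g)$ if and only if $h^*\in\operatorname{Sk}(g^{-1})$.

**Lemma 2.1.**

1. *If $g$ compresses $h$, then any finite set of vertices is contained in $g^jh$ for all $j\ll0$ and is disjoint from $g^jh$ for all $j\gg0$.*
2. *If $h\in\operatorname{Sk}(g)$ and $y$ is a vertex, then $g^ny\in h$ and $g^{-n}y\notin h$ for all $n\gg0$.*
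3. *If $h\in\operatorname{Sk}(g)$, then $g^p$ compresses $h$ for some $1\le p\le d$.*

*Proof.* (1) The chain $(g^jh)_{j\in\mathbb Z}$ is strictly decreasing. By (F1), no vertex lies in all its members, and no vertex lies in none.

(2) If $g^p$ compresses $h$, apply (1) to $g^p$ and $\{y,gy,\dots,g^{p-1}y\}$.

(3) By (F2), two of $h,gh,\dots,g^dh$ are not transverse. So $h$ and $g^ph$ are not transverse for some $1\le p\le d$. By (2), they are neither disjoint nor covering, and $g^{-p}h\not\subseteq h$. Hence $g^ph\subsetneq h$. ∎

Call $(a,b)$ a *ping-pong pair on $h$* if $ah$ and $bh$ are disjoint subsets of $h$. Its *length* is $\max(|a|,|b|)$. Such a pair freely generates a free semigroup. Indeed, positive words with different first letters send $h$ to disjoint sets, and every nonempty positive word compresses $h$.

**Inversions.** The cubical subdivision $X'$ has the same dimension as $X$ and, up to scale, the same metric. No automorphism of $X$ sends a halfspace of $X'$ to its complement. Intersecting a halfspace of $X'$ with the vertex set of $X$ gives a halfspace of $X$. This operation preserves ping-pong pairs and, by Lemma 2.1(1), compression. We therefore assume from now on that
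$$gh\ne h^*\quad\text{for all }g\in G\text{ and all halfspaces }h.\tag{2.1}$$

## 3. Short hyperbolic elements

Let $\Omega$ be a $G$-orbit of halfspaces. Let $\delta_\Omega(y,z)$ be the number of members of $\Omega$ containing exactly one of the vertices $y,z$. This is a $G$-invariant pseudometric, and $\sum_\Omega\delta_\Omega=2\delta$. Call $\Omega$ *bounded* if $\sup_{g\in G}\delta_\Omega(x,gx)<\infty$.

If $\delta_\Omega(x,sx)=0$ for all $s\in S$, then $\delta_\Omega$ vanishes on $Gx$. Hence, by (F1),
$$\delta_\Omega\text{ vanishes on }Gx\text{ for all but finitely many orbits }\Omega.\tag{3.1}$$

**Proposition 3.1.** *Every unbounded orbit contains a halfspace compressed by an element of length at most $2d$.*

*Proof.* Suppose no element of length at most $2d$ compresses a member of the orbit $\Omega$. We show that $\Omega$ is bounded. We may assume that it is infinite.

Make $\Omega$ a connected graph by joining $k$ to $sk$ for each $s\in S$. By assumption, distinct members at distance at most $2d$ are incomparable. Call a connected set of $d+1$ members a *block*. By (F2), every block contains a disjoint pair or a covering pair.

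*Step 1: a connected set $E\subseteq\Omega$ with at most $d+2$ members does not contain both a disjoint pair $\{p,q\}$ and a covering pair $\{p',q'\}$.*

Suppose it does. We first arrange that
$$\operatorname{dist}(p,p')+\operatorname{dist}(q,q')\le2d.$$
If the pairs share a member, label them so that $q=q'$. The sum is then at most $d+1\le 2d$. Otherwise, take a minimal tree in $E$ containing the four members. It has at most $d+1$ edges and at least two pendant edges, and its leaves are among the four members. Each pendant edge lies on only one of the two tree paths from $p$ to $p'$ and from $q$ to $q'$. So the sum is at most $2(d+1)-2$.

Choose $w,w'\in G$ with $wq=q'$, $w'p'=p$ and $|w|+|w'|\le2d$. By (2.1), $p\subsetneq q^*$. Thus $wp\subsetneq (q')^*\subseteq p'$, and so $w'wp\subsetneq p$. This is a contradiction.

In particular, each block has exactly one *type*, disjoint or covering.

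*Step 2: all blocks have the same type.*

Let $E$ be a block, let $C\subsetneq E$ be nonempty and connected, and let $k$ be adjacent to $C$. We can enlarge $C\cup\{k\}$ to a block inside the connected set $E\cup\{k\}$. By Step 1, the new block has the same type as $E$.

Using this move with $C$ a singleton, we can follow a path until our block meets any given block $E'$. Then we use it with $C\subseteq E'$ and $k\in E'\setminus C$, enlarging $C$ by one member each time, until our block equals $E'$.

*Step 3: conclusion.*

Replacing $\Omega$ by $\{k^*:k\in\Omega\}$ exchanges the types and changes neither the assumption nor $\delta_\Omega$. So we may assume that every block contains a disjoint pair.

Each $k\in\Omega$ lies in a block, whose members have the form $gk$ with $|g|\le d$. These members do not all contain $x$. Hence $k$ omits a vertex of the finite set $\{g^{-1}x:|g|\le d\}$. By (F1), the number $\nu$ of members of $\Omega$ containing $x$ is therefore finite. Exactly $\nu$ members contain $gx$, so $\delta_\Omega(x,gx)\le2\nu$ for all $g\in G$. ∎

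*Proof of Theorem C.* By (F3), $Gx$ is unbounded. By (3.1), some orbit of halfspaces is unbounded, and Proposition 3.1 applies. An element compressing a halfspace has unbounded orbits, so it is hyperbolic by (F3). ∎

## 4. The structure of unbounded orbits

We first show that, in the absence of short ping-pong pairs, membership in a skewer set propagates between comparable halfspaces.

**Lemma 4.1.** *Let $l\subseteq k$ be halfspaces with $k\in\operatorname{Sk}(b)$ and $l\notin\operatorname{Sk}(b)$. For every $e\ge1$ there is $1\le i\le d$ such that $l$ and $b^{ei}l$ are disjoint.*

*Proof.* By (F2), $l$ and $b^{ei}l$ are not transverse for some $1\le i\le d$. Let $y\in l$. By Lemma 2.1(2), $b^{-n}y\notin l$ for all large $n$. So $l$ and $b^{ei}l$ are not covering, and $b^{-ei}l\not\subseteq l$. The inclusion $b^{ei}l\subsetneq l$ is excluded because $l\notin\operatorname{Sk}(b)$. Only disjointness remains. ∎

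**Lemma 4.2.** *Let $a,b\in G$. Suppose that none of*
$$(a^{\varepsilon p},\ b^{\varepsilon q}a^{\varepsilon p}),\qquad \varepsilon=\pm1,\quad 1\le p\le d,\quad 1\le q\le d^2,$$
*is a ping-pong pair on any halfspace. If $k,l\in\operatorname{Sk}(a)$ are comparable and $k\in\operatorname{Sk}(b)$, then $l\in\operatorname{Sk}(b)$.*

*Proof.* We first prove:

$(\ast)$ If $h\in\operatorname{Sk}(b)$ and $a^p$ compresses $h$, with $1\le p\le d$, then $a^{pj}h\in\operatorname{Sk}(b)$ for all $j\in\mathbb Z$.

Choose $1\le e\le d$ such that $b^e$ compresses $h$. If $a^ph\notin\operatorname{Sk}(b)$, Lemma 4.1 gives $1\le i\le d$ such that $a^ph$ and $b^{ei}a^ph$ are disjoint. Both lie in $h$, contrary to the hypothesis. So $a^ph\in\operatorname{Sk}(b)$. The same argument for $a^{-1},b^{-1},h^*$ gives $a^{-p}h\in\operatorname{Sk}(b)$. Iterating proves $(\ast)$.

Replacing $a,b,k,l$ by $a^{-1},b^{-1},k^*,l^*$ if necessary, assume $l\subseteq k$. Choose $1\le p,p'\le d$ such that $a^p$ compresses $k$ and $a^{p'}$ compresses $l$. Put
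$$k'=a^{-pp'j}k,\qquad l'=a^{-pp'j}l,$$
with $j$ so large that $l'$ contains $x,bx,\dots,b^dx$.

We have $l'\subseteq k'$, and $k'\in\operatorname{Sk}(b)$ by $(\ast)$. For each $1\le i\le d$, the vertex $b^ix$ lies in $l'\cap b^il'$. So Lemma 4.1 with $e=1$ forces $l'\in\operatorname{Sk}(b)$. Applying $(\ast)$ to $l'$ gives $l\in\operatorname{Sk}(b)$. ∎

The next lemma requires no assumption about ping-pong pairs.

**Lemma 4.3.** *Suppose $a$ compresses $h$ and $|a|\le2d$. Put $h_j=a^jh$ and*
$$T=\{b\in G:\ |b|\le12d-2,\ \ b\text{ compresses }h_j\text{ for some }j\in\mathbb Z\}.$$
*Then $a\in T$, and $K=\langle T\rangle$ has index at most $2d$ in $G$.*

*Proof.* Clearly $a\in T$. Suppose the index exceeds $2d$. Since the Schreier graph of $G/K$ is connected, there are $g_0,\dots,g_{2d}$ with $|g_i|\le i$ in distinct left cosets. Thus, for $i\ne i'$,
$$g_i^{-1}g_{i'}\notin K,\qquad |g_i^{-1}g_{i'}|\le4d-1.\tag{4.1}$$
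Call the list $g_0h_j,\dots,g_{2d}h_j$ *level $j$*.

The members of a level are pairwise incomparable. Indeed, if $g_{i'}h_j\subseteq g_ih_j$, then $ag_i^{-1}g_{i'}$ compresses $h_j$ and has length at most $6d-1$. It therefore lies in $T$, contradicting (4.1).

For $j\ll0$, all members of level $j$ contain $x$. No two are then disjoint, so by (F2) some pair is covering. For $j\gg0$, no member contains $x$, so no pair is covering. Fix $j$ such that level $j-1$ has a covering pair and level $j$ has none.

The covering pair gives an element $f$ of the form (4.1) with $fh_{j-1}^*\subseteq h_{j-1}$. Equivalently,
$$afa^{-1}h_j^*\subseteq h_j.$$

At level $j$, every pair is disjoint or transverse. If each of the $2d+1$ members were disjoint from at most one other, we could select $d+1$ pairwise transverse members. So there are distinct indices $i,i_1,i_2$ such that $g_ih_j$ is disjoint from both $g_{i_1}h_j$ and $g_{i_2}h_j$. For $\nu=1,2$, put $f_\nu=g_i^{-1}g_{i_\nu}$. By (2.1), $f_\nu h_j\subsetneq h_j^*$.

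It follows that $b_\nu=afa^{-1}f_\nu$ compresses $h_j$. Its length is at most $4d+2(4d-1)=12d-2$, so $b_\nu\in T$. Then $g_{i_1}^{-1}g_{i_2}=b_1^{-1}b_2\in K$, contradicting (4.1). ∎

**Proposition 4.4.** *Suppose $G$ has no ping-pong pair of length at most $12d^3$. If $a$ compresses $h$ and $|a|\le2d$, then there is a subgroup $K\ni a$ of index at most $2d$ such that $gh\in\operatorname{Sk}(a)$ for all $g\in K$.*

*Proof.* Take $T$ and $K$ from Lemma 4.3. Make each skewer set a graph by joining comparable halfspaces. Let $L$ be the component of $\operatorname{Sk}(a)$ containing $h$. It contains every $h_j$.

Let $b\in T$ compress $h_j$, and let $L_b$ be the component of $\operatorname{Sk}(b)$ containing $h_j$. Since $bh_j$ is comparable with $h_j$, we have $bL_b=L_b$. Now
$$d|a|+d^2|b|\le 12d^3,\qquad d|b|+d^2|a|\le 2d^3+12d^2-2d\le12d^3.$$
So Lemma 4.2 applies to both $(a,b)$ and $(b,a)$.

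Applying it along paths starting at $h_j$ gives $L\subseteq\operatorname{Sk}(b)$, and hence $L\subseteq L_b$. Symmetrically, $L_b\subseteq L$. Thus every $b\in T$ preserves $L$, and so does $K$. ∎

## 5. The invariant flat

Call a set $\Sigma$ of halfspaces *thin* if there is a constant $C_\Sigma$ such that each member of $\Sigma$ is incomparable with at most $C_\Sigma$ members of $\Sigma$.

**Lemma 5.1.** *Let $K\le G$ and $a\in K$. Every $K$-invariant set $L\subseteq\operatorname{Sk}(a)$ has a finite partition into thin sets which are permuted by $K$.*

*Proof.* By Lemma 2.1(3), $\alpha=a^{d!}$ compresses every member of $L$. Call the $\langle\alpha\rangle$-orbits in $L$ *strands*. By Lemma 2.1(1), each strand has a member containing $\alpha x$ but not $x$. So there are finitely many strands.

For $k\in L$, put $k^\uparrow=\{l\in L:l\supseteq k\}$. Write $k\sim l$ if $k^\uparrow$ and $l^\uparrow$ have finite symmetric difference. This is a $K$-invariant equivalence relation.

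The intersection of $k^\uparrow$ with a strand $\{\alpha^jl\}$ is either empty or of the form $\{\alpha^jl:j\le j_0\}$. Since $(\alpha k)^\uparrow=\alpha(k^\uparrow)$, it follows that $\alpha k\sim k$. So each class is a union of strands, and there are finitely many classes.

Let $k\sim l$. The set $l^\uparrow$ contains $\alpha^{-j}l$ for all $j\ge0$, so $\alpha^{-j}l\supseteq k$ for all large $j$. Symmetrically, $\alpha^{-j}k\supseteq l$, that is, $\alpha^jl\subseteq k$, for all large $j$. Thus $k$ is incomparable with only finitely many members of the strand of $l$, and hence with only finitely many members of its own class. This last number is constant as $k$ runs along a strand. So each class is thin. ∎

**Lemma 5.2.** *Suppose there is a finite family $\mathcal F$ of thin sets, permuted by $G$, whose union contains every unbounded orbit. Then alternative (2) of Theorem A holds.*

*Proof.* Let $G_0$ be the kernel of the action on $\mathcal F$. It has finite index. For $\Sigma\in\mathcal F$ and vertices $y,z$, put
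$$\beta_\Sigma(y,z)=\sum_{k\in\Sigma}\big(\mathbf 1_k(z)-\mathbf 1_k(y)\big).$$
Only finitely many terms are nonzero, and
$$|\beta_\Sigma|\le\delta,\qquad \beta_\Sigma(y,z)+\beta_\Sigma(z,z')=\beta_\Sigma(y,z'),\qquad \beta_{g\Sigma}(gy,gz)=\beta_\Sigma(y,z).$$
Hence $\chi_\Sigma(g)=\beta_\Sigma(x,gx)$ defines a homomorphism $G_0\to\mathbb Z$ that does not depend on $x$. Moreover, $\chi_{t\Sigma}(tgt^{-1})=\chi_\Sigma(g)$ for all $t\in G$. So $H=\bigcap_\Sigma\ker\chi_\Sigma$ is normal in $G$, and $G_0/H$ embeds in $\mathbb Z^{\mathcal F}$.

Let $g\in H$ and $\Sigma\in\mathcal F$. The sets
$$\{k\in\Sigma: gx\in k,\ x\notin k\}\quad\text{and}\quad\{k\in\Sigma: x\in k,\ gx\notin k\}$$
have the same size. Every member of one is incomparable with every member of the other. So each has at most $C_\Sigma$ members, and
$$2\delta(x,gx)\le\sum_{\Sigma\in\mathcal F}2C_\Sigma+\sum_{\Omega\text{ bounded}}\delta_\Omega(x,gx).$$
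By (3.1), the right side is bounded independently of $g$. By (F3), $Y=\operatorname{Fix}(H)$ is a nonempty closed convex set. It is $G$-invariant, and $G/H$ acts on it by semisimple isometries.

For $y\in Y$, $g\in G_0$ and $\Sigma\in\mathcal F$,
$$|\chi_\Sigma(g)|\le\delta(x,gx)\le\sqrt d\,\big(\rho(y,gy)+2\rho(x,y)\big).$$
So only finitely many elements of $G_0/H$ move $y$ by at most any given distance. Thus $G_0/H$, and hence $G/H$, acts properly on $Y$. Now (F4) gives a flat on which $G/H$ acts properly and cocompactly. ∎

*Proof of Theorem A.* Suppose (1) fails, and let $\Omega$ be an unbounded orbit. By Proposition 3.1, some $h\in\Omega$ is compressed by an element $a$ with $|a|\le2d$. By Proposition 4.4 and Lemma 5.1, there is a finite-index subgroup $K$ such that the $K$-orbit of $h$ is a union of finitely many thin sets permuted by $K$. Their $G$-translates form a finite $G$-invariant family of thin sets with union $\Omega$. By (3.1), there are only finitely many unbounded orbits. So Lemma 5.2 gives (2).

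Suppose now that (1) and (2) both hold. By Bieberbach's theorem, the image of $G$ in $\operatorname{Isom}(F)$ is virtually abelian. So $a^n$ and $b^n$ commute on $F$ for arbitrarily large $n$. Take a vertex $z\in h$ and a point $y\in F$. For these $n$,
$$\rho(a^nb^nz,\ b^na^nz)\le2\rho(z,y).$$
But the $n$ distinct halfspaces $ah,\dots,a^nh$ all contain $a^nb^nz$ and omit $b^na^nz$. This contradicts (F1) for large $n$.

Finally, (2) does not depend on $S$. If it fails, then (1) holds for every finite generating set, which gives the bound on $\omega(G)$. ∎

*Proof of Corollary B.* In case (2), the kernel of the action on $F$ is finite and the image is virtually abelian. A finitely generated finite-by-(virtually abelian) group is virtually abelian; see for example [GJN, §5]. So if $G$ is not virtually abelian, (1) holds for every finite generating set. ∎

## 6. Short free subgroups

A word in $U^{\pm1},V^{\pm1}$ is *balanced* if both exponent sums are zero. For an integer $r\ge d$, define
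$$n_0=0,\qquad n_{i+1}=d\,5^r(n_i+dr),\qquad n(d,r)=n_{6d+2}.$$

**Proposition 6.1.** *Let $U,V\in G$, and let $h$ be a halfspace comparable with both $Uh$ and $Vh$. Suppose a balanced word $c$ in $U,V$ of length at most $r$ compresses $h$, where $r\ge d$. Then each of $h$ and $h^*$ has a ping-pong pair of length at most $n(d,r)$ in $U,V$.*

*Proof.* In this proof, lengths are measured in $U,V$. Write $n=n(d,r)$, and let $B$ be the ball of radius $r$ in $\langle U,V\rangle$. It has at most $5^r$ elements.

The hypotheses are unchanged on replacing $(h,c)$ by $(h^*,c^{-1})$, so it suffices to treat $h$. Suppose there is no ping-pong pair on $h$ of length at most $n$. Consider the monoid
$$P=\{g\in\langle U,V\rangle: gh\subseteq h\}.$$
After inverting $U$ or $V$ if necessary, we have $U,V\in P$.

*Step 1: if $g,t\in P$ and $d|g|+|t|\le n$, then $g^eth\subseteq gh\cap th$ for some $0\le e\le d$.*

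The halfspaces $g^ith$, $0\le i\le d$, lie in $h$. So no two are covering, and by assumption no two are disjoint. By (F2), two are comparable. Hence $th$ is comparable with $g^ith$ for some $1\le i\le d$. Since $g^ith\subseteq gh$, the smaller of these two halfspaces lies in $gh\cap th$.

*Step 2: if $t\in P$, $w\in\langle U,V\rangle$ and $|t|+d|w|\le n$, there is $t'\in P$ with $t'h\subseteq wth$ and $|t'|\le|t|+d|w|$.*

By induction on $|w|$, it suffices to treat a single letter $w$. If $w\in P$, take $t'=wt$. Otherwise $w^{-1}\in P$, and Step 1 gives $w^{-e}th\subseteq w^{-1}h\cap th$ for some $0\le e\le d$. Take $t'=w^{1-e}t$.

*Step 3: there are halfspaces $h=q_0\supseteq q_1\supseteq\dots\supseteq q_{6d+2}$ such that*
$$q_{i+1}\subseteq wq_i\qquad\text{for all }w\in B\text{ and }0\le i\le 6d+1.\tag{6.1}$$

We construct $q_i=t_ih$ with $t_i\in P$ and $|t_i|\le n_i$, starting from $t_0=1$. For each $w\in B$, Step 2 gives $g_w\in P$ with $g_wh\subseteq wq_i$ and $|g_w|\le n_i+dr$. Combine these elements one at a time by Step 1, always putting the new $g_w$ in the role of $g$. Each adds at most $d(n_i+dr)$ to the length. We obtain $t_{i+1}\in P$ with $|t_{i+1}|\le n_{i+1}$ and $t_{i+1}h\subseteq\bigcap_{w\in B}g_wh$.

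For $s\in\{U,V\}$ and a halfspace $q$, let
$$D_s(q)=\{l\text{ a halfspace}:\ q\subseteq l\subseteq h,\ \ l\not\subseteq sh\}.$$
This set is finite by (F1), and it can only grow as $q$ shrinks.

*Step 4: for some $i\in\{1,4,7,\dots,6d+1\}$, we have $D_s(q_{i-1})=D_s(q_{i+1})$ for both $s=U$ and $s=V$.*

There are $2d+1$ such indices. If the claim fails, equality fails for one $s$ at $d+1$ of them, say $i_0>i_1>\dots>i_d$. Choose $l_j\in D_s(q_{i_j+1})\setminus D_s(q_{i_j-1})$. Then
$$q_{i_j+1}\subseteq l_j\subseteq h,\qquad l_j\not\subseteq sh,\qquad q_{i_j-1}\not\subseteq l_j.$$
Let $j<j'$ and $e=j'-j$. Since $s^e\in B$ and $i_{j'}+2\le i_j-1$, (6.1) gives
$$q_{i_j-1}\subseteq q_{i_{j'}+2}\subseteq s^eq_{i_{j'}+1}\subseteq s^el_{j'}\subseteq sh.$$
It follows that $l_j$ and $s^el_{j'}$ are incomparable. Both contain $q_{i_j+1}$ and lie in $h$, so they are transverse. Thus $l_0,sl_1,\dots,s^dl_d$ are pairwise transverse, contradicting (F2).

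*Step 5: conclusion.*

Put $q=q_i$, with $i$ as in Step 4. By (6.1), $q_{i+1}\subseteq w^{-1}q\subseteq q_{i-1}$ for all $w\in B$. Hence $D_s(w^{-1}q)=D_s(q)$.

For a halfspace $k$, let $\eta(k)$ be the finite number of halfspaces $l$ with $q\subseteq l\subseteq k$. For $w\in B$ and $s\in\{U,V\}$,
$$\eta(wh)-\eta(wsh)=\#D_s(w^{-1}q)=\#D_s(q).$$
All prefixes of $c$ lie in $B$. As $w$ runs through them, each letter $s$ lowers $\eta(wh)$ by $\#D_s(q)$, and each letter $s^{-1}$ raises it by the same amount. Since $c$ is balanced, $\eta(ch)=\eta(h)$.

On the other hand, $ch\subsetneq h$ and $q\subseteq h$, so $\eta(ch)<\eta(h)$. This is a contradiction. ∎

Let $R$ be the Ramsey number $R(3,d+1)$, and put $M=R!$.

**Proposition 6.2.** *Let $u,v\in G$ and $r\ge d$. Suppose a balanced word $c$ of length at most $r$ in $U=u^M$ and $V=v^M$ compresses a halfspace. Then two elements of length at most $8M\,n(d,r)$ in $u,v$ freely generate a free group of rank $2$.*

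*Proof.* Now measure lengths in $u,v$. Call a halfspace $k$ *$\ell$-split* if it has three pairwise disjoint translates by elements of length at most $\ell$. Put $\ell=2M\,n(d,r)$, and note that $\ell\ge R+Mr$.

Let $c$ compress $h$, and put $h_j=c^jh$. We claim that, for some $j$, both $h_j$ and $h_j^*$ are $\ell$-split.

*Case 1: some $h_j$ is comparable with both $Uh_j$ and $Vh_j$.*

By Proposition 6.1, both $h_j$ and $h_j^*$ have ping-pong pairs of length at most $\ell/2$. If $(a,b)$ is a ping-pong pair on $k$, then $ak$, $bak$ and $b^2k$ are pairwise disjoint. The claim follows.

*Case 2: for every $j$ there is $w\in\{u,v\}$ such that $h_j$ and $w^Mh_j$ are incomparable.*

Each of $1,\dots,R-1$ divides $M$, so $h_j,wh_j,\dots,w^{R-1}h_j$ are pairwise incomparable. By Ramsey's theorem and (F2), three of them are pairwise non-transverse. If $p,q$ were disjoint and $p,q'$ were covering, we would have $q\subseteq p^*\subseteq q'$. So the three are pairwise disjoint or pairwise covering. Thus, for every $j$, one of $h_j$ and $h_j^*$ is $R$-split.

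For $j\ll0$, every $gh_j$ with $|g|\le R$ contains $x$, so $h_j$ is not $R$-split. Likewise, $h_j^*$ is not $R$-split for $j\gg0$. Hence there is a least $j$ such that $h_j$ is $R$-split. Then $h_{j-1}^*=c^{-1}h_j^*$ is $R$-split, so $h_j^*$ is $(R+Mr)$-split. This proves the claim.

Put $k=h_j$. Translating the two triples, we find $f_1,f_2,f_1',f_2'$ of length at most $2\ell$ with the following properties: $A_1=f_1k$ and $A_2=f_2k$ are disjoint subsets of $k^*$, while $B_1=f_1'k^*$ and $B_2=f_2'k^*$ are disjoint subsets of $k$. These four sets are nonempty and pairwise disjoint.

The element $y_i=f_i(f_i')^{-1}$ has length at most $4\ell$ and satisfies $y_iB_i^*=A_i$ and $y_i^{-1}A_i^*=B_i$. So every nonzero power of $y_i$ maps $A_{3-i}\cup B_{3-i}$ into $A_i\cup B_i$. By the ping-pong lemma, $y_1$ and $y_2$ freely generate a free group. ∎

*Proof of Theorem D.* As in the proof of Corollary B, alternative (1) of Theorem A holds. So there are $u,v\in G$ of length at most $12d^3$ that freely generate a free semigroup. Put $U=u^M$, $V=v^M$ and
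$$z_i=U^iVU^{-i}V^{-1},\qquad 0\le i\le m.$$
These $m+1$ elements are distinct, because no positive power of $U$ commutes with $V$. Since point stabilizers have order at most $m$, the group $\langle z_0,\dots,z_m\rangle$ fixes no point.

By Theorem C applied to this group, a product of at most $2d$ of the $z_i^{\pm1}$ compresses a halfspace. This product is a balanced word in $U,V$ of length at most $4d(m+1)$. Proposition 6.2 now proves the theorem, with
$$N(d,m)=96\,d^3\,M\;n\big(d,\,4d(m+1)\big).\qquad ∎$$

**Corollary 6.3 (uniform non-amenability).** *Under the hypotheses of Theorem D, for every finite nonempty $A\subseteq G$ there is $s\in S$ with*
$$\#(sA\setminus A)\ge\frac{\#A}{2N(d,m)}.$$

*Proof.* Let $y_1,y_2$ be given by Theorem D. The edges $\{g,y_ig\}$ with both ends in $A$ form a forest, so there are fewer than $\#A$ of them. Hence $\#(y_iA\setminus A)\ge\#A/2$ for some $i$. The function $g\mapsto\#(gA\setminus A)$ is subadditive and invariant under inversion, which gives the claim. ∎

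## 7. Lower bounds for the constants

**The bound $2d$ in Theorem C is optimal.** Give $\mathbb R^d$ its standard cubulation. Let $S$ consist of the reflections $x_1\mapsto-x_1$ and $x_d\mapsto2-x_d$, together with the transpositions of consecutive coordinates. There is no global fixed point.

There are two orbits of halfspaces, exchanged by complementation. Up to loops, the Schreier graph of one of them is the line
$$\dots,\ \{x_1\ge1\},\ \dots,\ \{x_d\ge1\},\ \{x_d\le1\},\ \dots,\ \{x_1\le1\},\ \{x_1\ge-1\},\ \dots$$
Distinct comparable halfspaces on this line are at distance at least $2d$. So no shorter element compresses a halfspace.

**Short elements of infinite order need length at least $d+1$.** Let $W=\langle a\rangle*\langle b\rangle=\mathbb Z/2*\mathbb Z/3$, with Bass–Serre tree $\mathcal T$. The group $W^d\rtimes\operatorname{Sym}(d)$ is not virtually abelian and acts properly and cocompactly on $\mathcal T^d$.

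It is generated by $d+1$ elements: $a$ in the first coordinate, $b$ in the last coordinate, and the transpositions of consecutive coordinates. Every proper subset of these generates a finite group. So all elements of length at most $d$ have finite order, and the length bounds in Theorems A and D must be at least $d+1$.

**The constant in Theorem D must depend on $m$.** The group
$$G_n=\langle a,t\mid a^2,\ [a,t^iat^{-i}]\ \ (1\le i\le n)\rangle$$
is an HNN extension of $(\mathbb Z/2)^{n+1}$, so it acts on a tree with stabilizers of bounded order. It surjects onto $\mathbb Z/2\wr\mathbb Z$, so it is not virtually abelian.

Each relation of the metabelian group $\mathbb Z/2\wr\mathbb Z$ holds in $G_n$ for all large $n$. Hence, for any $N$ and all large $n$, no two elements of length at most $N$ in $G_n$ freely generate a free group of rank $2$.
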